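\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator\dist{\mathrm{dist}}
\DeclareMathOperator\sd{\mathrm{sd}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\W}{{\mathcal W}}

\title{Face numbers and presentations of the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of Murai and Novik, conjectured by Kalai, bounds the number of generators of the fundamental group of a triangulated manifold by its face numbers. We bound the relations as well, and show that the result is nearly optimal for every group. For $d\geq 4$, the least number of facets of a closed combinatorial $d$-manifold with nontrivial fundamental group $G$ is $d^2m(G)+d^3\tau(G)$, up to an absolute constant and powers of $\log(2+\tau(G))$. Here $m(G)$ is the least number of generators of $G$, and $\tau(G)$ is the least number of relators in a presentation whose relators have length at most three. The lower bound comes from a homotopical inequality that holds in every degree. As a further application, the least number of facets of a $d$-manifold that dominates a given complex of homotopy dimension $h$ has order exactly $d^{h+1}$.
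\end{abstract}

\section{Introduction}

According to the lower bound theorem of Barnette \cite{Barnette} and Kalai \cite{Kalai}, no closed triangulated $d$-manifold has fewer faces than a stacked sphere with the same number of vertices. A central problem in face enumeration is to decide how many more faces are forced by the topology of the manifold. For Betti numbers there is a well-developed theory, see \cite{Adiprasito,NS-Gor,NS-Socles,PP}. Much less is known about invariants that homology does not detect.

Let $\Delta$ be a connected closed combinatorial manifold of dimension $d\geq 3$. Write $f_i(\Delta)$ for the number of its $i$-dimensional faces, and $m(G)$ for the least number of generators of a group $G$. Settling a conjecture of Kalai, Murai and Novik \cite{MN} proved that
\begin{equation}\label{eq:MN}
g_2(\Delta):=f_1(\Delta)-(d+1)f_0(\Delta)+\binom{d+2}{2}\ \geq\ \binom{d+2}{2}\,m(\pi_1(\Delta)).
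\end{equation}
For the number of facets this gives
\begin{equation}\label{eq:rank}
f_d(\Delta)\geq (d-1)(d+2)\,m(\pi_1(\Delta))+d+2
\end{equation}
(see Section 4). These inequalities have the right order for free groups, but they do not distinguish a two-generator group of enormous complexity from the free group of rank two. Other work relating the fundamental group to the size of a complex includes \cite{BBB,FS,GMMP,Pavesic}. For instance, Pave\v{s}i\'c \cite{Pavesic} showed that a non-free fundamental group forces at least $3d+1$ vertices.

The aim of this paper is to determine, for every group and in all dimensions $d\geq4$ at once, how many facets the fundamental group forces. For a finitely presented group $G$, let $\Phi_d(G)$ be the least number of facets of a connected closed combinatorial $d$-manifold with fundamental group $G$. Let $\tau(G)$ be the least number of relators in a finite presentation of $G$ in which every relator has length at most three. This is a variant of Delzant's invariant \cite{Delzant} and of the simplicial complexity of \cite{BBB}. It vanishes exactly when $G$ is free.

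\begin{theorem}\label{main1}
There are absolute constants $c,C>0$ with the following property. If $d\geq 4$ and $G$ is a nontrivial finitely presented group with $m=m(G)$ and $\tau=\tau(G)$, then
$$c\left(d^2m+\frac{d^3\,\tau}{\log^2(2+\tau)}\right)\ \leq\ \Phi_d(G)\ \leq\ C\left(d^2m+d^3\,\tau\log(2+\tau)\right).$$
\end{theorem}

Thus a generator costs about $d^2$ facets, a relation costs about $d^3$, and up to logarithms nothing else about the group matters. The logarithms do not involve $d$. In particular, every closed combinatorial $d$-manifold with fewer than a small constant times $d^3$ facets has a free fundamental group.

The lower bound is the degree two case of the following result, which is our main theorem.

\begin{theorem}\label{main2}
For each $k\geq 2$ there is a constant $C_k$ with the following property. Let $\Delta$ be a connected closed combinatorial manifold of dimension $d\geq k$ with $N$ facets. Then there are a connected simplicial complex $Y$ of dimension at most $k$ and a map $\beta:Y\to\Delta$ such that
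\begin{itemize}
\item[(a)] $\beta$ induces an isomorphism of fundamental groups;
\item[(b)] every map to $\Delta$ from a CW complex of dimension at most $k$ factors through $\beta$ up to homotopy;
\item[(c)] for $1\leq j\leq k$,
$$f_j(Y)\leq C_k\,\frac{N}{d^{j+1}}\,\log^j\left(2+\frac{N}{d^{j+1}}\right).$$
\end{itemize}
\end{theorem}

For the $j$th Betti number, a bound of order $N/d^{j+1}$ follows from the $g$-theorem for manifolds, which rests on the hard Lefschetz property \cite{Adiprasito,NS-Gor,PP}. Theorem \ref{main2} replaces the Betti number by the number of cells in a homotopy model, and its proof uses no commutative algebra. It therefore also controls relators, torsion, and homology with arbitrary local coefficients.

Recall that a space $Z$ \textbf{dominates} $X$ if the identity map of $X$ factors through $Z$ up to homotopy. The \textbf{homotopy dimension} of $X$ is the least dimension of a CW complex that dominates $X$. The next result has no logarithmic loss.

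\begin{theorem}\label{main3}
Let $X$ be a connected finite complex of homotopy dimension $h\geq 1$, and let $d\geq 2h$. The least number of facets of a connected closed combinatorial $d$-manifold that dominates $X$ lies between $c_h\,d^{h+1}$ and $C_X\,d^{h+1}$. Here $c_h>0$ depends only on $h$, and $C_X$ depends only on $X$.
\end{theorem}

These results are less precise than \eqref{eq:MN} in several respects. The constants are not sharp, and we have not been able to remove the logarithms from Theorems \ref{main1} and \ref{main2}. Also, our bounds concern the facets of combinatorial manifolds. We do not obtain an analogue of \eqref{eq:MN} for $g_3$.

The idea behind Theorem \ref{main2} is to treat the set of facets as a metric space. A step from a facet to a nearby one changes only a bounded number of vertices, so sets of diameter $\varepsilon d$ carry no low-dimensional topology. At the same time, each ball of radius one contains more than $d$ facets. This makes the methods of systolic geometry \cite{Gromov} available. We use the minimal separators of Guth and Papasoglu \cite{Guth,Papasoglu}, which Avvakumov and Karasev \cite{AK} adapted to simplicial complexes. We combine them with the layered decompositions of Linial and Saks \cite{LS} and with region growing \cite{GVY}. When $N$ is exponentially large we instead average over orderings of the vertices, as is done with the $\mu$-numbers in \cite{BD,MN}.

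Here is an outline of the paper. Section 2 explains how covers of the set of facets produce homotopy models. Section 3 constructs efficient covers of graphs. In Section 4 we prove Theorem \ref{main2} and the lower bounds of Theorems \ref{main1} and \ref{main3}. The upper bounds are established in Section 5.

\section{Preliminaries}

In this section we fix terminology and reduce Theorem \ref{main2} to a covering problem. Logarithms are natural unless a base is shown.

\subsection{Combinatorial manifolds}

All simplicial complexes are finite, and we identify them with their geometric realizations. The barycentric subdivision of $\Delta$ is denoted by $\sd(\Delta)$. A \textbf{closed combinatorial $d$-manifold} is a simplicial complex in which each vertex link is a PL $(d-1)$-sphere. We refer to \cite{RS} for PL topology.

For the rest of this section, $\Delta$ is a connected closed combinatorial $d$-manifold and $2\leq k\leq d$. Let $P$ be the poset of faces of $\Delta$ with at least $d+1-k$ vertices. Its order complex $|P|$ is a subcomplex of $\sd(\Delta)$, namely the $k$-skeleton of the dual cell decomposition. Hence the inclusion $|P|\to\Delta$ is an isomorphism on $\pi_1$, and every map to $\Delta$ from a CW complex of dimension at most $k$ is homotopic to a map into $|P|$.

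The \textbf{facet graph} $\Gamma$ has the facets of $\Delta$ as its vertices. Two distinct facets are adjacent if their intersection belongs to $P$. This graph is connected, and
\begin{equation}\label{eq:hamming}
|F\setminus F'|\leq k\cdot\dist_\Gamma(F,F')\quad\mbox{for all facets } F,F'.
\end{equation}
Each facet has at least $d+1$ neighbors in $\Gamma$, one across each of its $(d-1)$-faces. The diameter of a set of vertices of a graph is always measured in the whole graph.

\subsection{Covers and their nerves}

The \textbf{nerve} of an indexed family of nonempty sets is the simplicial complex whose faces are the subfamilies with a common element. A finite family $\U$ of nonempty sets of facets is an \textbf{admissible cover} if
\begin{itemize}
\item[(i)] each $U\in\U$ induces a connected subgraph of $\Gamma$, and
\item[(ii)] for each $R\in P$, some member $U(R)\in\U$ includes all facets that contain $R$.
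\end{itemize}
We regard the choice of $U(R)$ as part of the cover, and write $Y(\U)$ for the $k$-skeleton of the nerve of $\U$. A chain of $P$ has at most $k+1$ elements, and all of them lie in a common facet. So $R\mapsto U(R)$ defines a simplicial map
$$\alpha:|P|\to Y(\U).$$

\begin{lemma}\label{nerve}
Let $\U$ be an admissible cover. Then $Y(\U)$ is connected, and $\alpha$ is surjective on $\pi_1$. Consequently, if $\beta:Y(\U)\to\Delta$ is a map such that $\beta\alpha$ is homotopic to the inclusion of $|P|$, then $\beta$ satisfies (a) and (b) of Theorem \ref{main2}.
\end{lemma}

\begin{proof}
If $F\in U$, then $U$ is equal or adjacent to $U(F)$. Since $|P|$ is connected, so is $Y(\U)$.

Suppose $F,F'\in U$ are adjacent in $\Gamma$, and let $R=F\cap F'$. Both $\{U,U(F),U(R)\}$ and $\{U,U(F'),U(R)\}$ are faces of $Y(\U)$. Hence the edge path $U(F),U,U(F')$ is homotopic, with endpoints fixed, to the image of the path $F,R,F'$. By (i), for \emph{any} $F,F'\in U$ the path $U(F),U,U(F')$ is homotopic to the image of a path from $F$ to $F'$ in $|P|$.

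Now let $U_0,U_1,\ldots,U_r=U_0$ be an edge loop based at $U_0=U(F_0)$, where $F_0$ is a facet. Choose $F_i\in U_{i-1}\cap U_i$ for $1\leq i\leq r$, and set $F_{r+1}=F_0$. The face $\{U_{i-1},U_i,U(F_i)\}$ allows us to reroute the $i$th edge through $U(F_i)$. The loop then becomes the concatenation of the paths $U(F_i),U_i,U(F_{i+1})$ for $0\leq i\leq r$. So its class lies in the image of $\alpha_*$.

If $\beta\alpha$ is homotopic to the inclusion, then $\beta_*\alpha_*$ is an isomorphism. As $\alpha_*$ is onto, (a) follows. Part (b) holds because the maps in question factor through $|P|$ up to homotopy.
\end{proof}

\begin{lemma}\label{small}
Let $\U$ be an admissible cover whose members have diameter at most $D$ in $\Gamma$, where $k+k(k+1)D\leq d$. Then there is a map $\beta:Y(\U)\to\Delta$ such that $\beta\alpha$ is homotopic to the inclusion of $|P|$.
\end{lemma}

\begin{proof}
Pick a facet $F_U$ in each $U\in\U$. Let $\Sigma$ be a nonempty face of $Y(\U)$, and let $F$ be a facet that lies in all of its members. By \eqref{eq:hamming}, the face $\bigcap_{U\in\Sigma}F_U$ omits at most $k(k+1)D\leq d-k$ vertices of $F$. It therefore meets every $R\in P$ with $R\subseteq F$, and in particular it is nonempty. Sending $\Sigma$ to this face reverses inclusions, and so defines a simplicial map $\beta:\sd(Y(\U))\to\sd(\Delta)$.

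To a chain $R_0\subset\cdots\subset R_i$ of $P$ assign the subcomplex of $\Delta$ generated by $R_i$ and $F_{U(R_0)},\ldots,F_{U(R_i)}$. We have just seen that these faces have a common vertex, so the subcomplex is a cone. The assignment is monotone in the chain, and it carries both $\beta\alpha$ and the inclusion. The two maps are homotopic by the carrier lemma \cite[Lemma 10.1]{Bjorner}.
\end{proof}

\section{Covers of graphs}

This section concerns graphs only. For a set $S$ of vertices, $B(S,r)$ is the set of vertices at distance at most $r$ from $S$, and $S^+=B(S,1)$. Our goal is the following statement.

\begin{proposition}\label{graph}
Let $H$ be a connected graph with $n$ vertices, and let $k,q$ be positive integers with $\log(1+n)\leq q/8$. Set $M_j=n(2/q)^j$. There is a family $\W$ of sets of vertices such that
\begin{itemize}
\item[(i)] each member induces a connected subgraph and has diameter at most $24qk+2$;
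\item[(ii)] each ball $B(x,1)$ is contained in a member;
\item[(iii)] for $1\leq j\leq k$, the nerve of $\W$ has at most $2\cdot 3^jM_j\log^j(1+M_j)$ faces of dimension $j$.
\end{itemize}
\end{proposition}

We first describe the family. The \textbf{clusters} of a vertex set $A$ are the classes of the equivalence relation on $A$ generated by $\dist(x,y)\leq 2$. Call $Z\subseteq A$ a \textbf{separator} of $A$ if each cluster of $A\setminus Z$ has diameter at most $24qk$.

Let $Z_0$ be the set of all vertices. Given $Z_i$, let $Z_{i+1}$ be a separator of $Z_i$ that minimizes $|Z_{i+1}^+|$ and, subject to this, minimizes $|Z_{i+1}|$. Deleting one vertex from a nonempty set gives a separator of it. So the sets $Z_i$ decrease strictly until they become empty.

The members of $\W$ of \textbf{level} $i$ are the sets $A^+$, where $A$ is a cluster of $Z_i\setminus Z_{i+1}$. Every vertex lies in one of these clusters for some $i$, so (i) and (ii) are immediate. Members of the same level are disjoint, because distinct clusters of one set are at distance at least three. Thus (iii) will follow if the sets $Z_i^+$ shrink fast enough.

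\begin{lemma}\label{compare}
Let $S$ be a set of $M\geq 1$ vertices, and let $r\geq 0$ be an integer with $r+4q\leq 12qk$. Then for every $i\geq 0$,
$$\big|Z_{i+1}^+\cap B(S,r)\big|\ \leq\ 2\big((M+1)^{1/q}-1\big)\,\big|Z_i^+\cap B(S,r+4q)\big|.$$
\end{lemma}

\begin{proof}
Let $S=\{x_1,\ldots,x_M\}$ and $V=|Z_i^+\cap B(S,r+4q)|$. Since $Z_{i+1}\subseteq Z_i$, we may assume that $V>0$. We choose radii $\rho_1,\ldots,\rho_M$ in turn. Given the earlier ones, put
$$v_a(t)=\frac VM+\Big|\big(Z_i^+\cap B(x_a,t)\big)\setminus\bigcup_{b<a}B(x_b,\rho_b)\Big|.$$
Then $v_a(r+4q)\leq (M+1)v_a(r)$. So we can pick $\rho_a\in\{r,r+4,\ldots,r+4q-4\}$ with
$$v_a(\rho_a+4)\leq (M+1)^{1/q}\,v_a(\rho_a).$$
The sets counted in $v_1(\rho_1),\ldots,v_M(\rho_M)$ are disjoint subsets of $Z_i^+\cap B(S,r+4q)$. Hence $\sum_a v_a(\rho_a)\leq 2V$.

Let $E=\bigcup_a B(x_a,\rho_a+3)$. For $z\in E$, let $a(z)$ be the least $a$ with $z\in B(x_a,\rho_a+3)$. Define
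$$T_a=\{z\in Z_i\cap E: a(z)=a,\ \dist(z,x_a)\geq\rho_a+2\},\qquad Z=(Z_{i+1}\setminus E)\cup\bigcup_a T_a.$$

We claim that $Z$ is a separator of $Z_i$. Suppose $z,z'\in Z_i\setminus Z$ are at distance at most two, and $z\in E$. Then $\dist(z,x_{a(z)})\leq\rho_{a(z)}+1$, so $z'\in E$ and $a(z')\leq a(z)$. By symmetry, $a(z')=a(z)$. Thus a cluster of $Z_i\setminus Z$ that meets $E$ lies in a single ball $B(x_a,\rho_a+1)$, whose diameter is at most $24qk$. A cluster that misses $E$ is contained in a cluster of $Z_i\setminus Z_{i+1}$. This proves the claim.

The set $T_a^+$ lies in $Z_i^+\cap B(x_a,\rho_a+4)$, and it misses $B(x_b,\rho_b)$ for all $b\leq a$. Therefore
$$\sum_a|T_a^+|\leq\sum_a\big(v_a(\rho_a+4)-v_a(\rho_a)\big)\leq 2\big((M+1)^{1/q}-1\big)V.$$
Moreover, $(Z_{i+1}\setminus E)^+\subseteq Z_{i+1}^+\setminus B(S,r)$. The minimality of $Z_{i+1}$ now gives
$$|Z_{i+1}^+|\leq|Z^+|\leq|Z_{i+1}^+|-\big|Z_{i+1}^+\cap B(S,r)\big|+2\big((M+1)^{1/q}-1\big)V,$$
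as required.
\end{proof}

We use this lemma twice. With a single center, it shows that $Z_j$ survives only in regions of large volume. With one center for each such region, it bounds the size of $Z_j^+$.

\smallskip\noindent{\it Proof of Proposition \ref{graph}: \ }
Fix $1\leq j\leq k$. The members of $\W$ that contain a vertex $x$ have distinct levels, and $x\in Z_i^+$ for each of these levels $i$. Let $\ell(x)$ be the largest $i$ with $x\in Z_i^+$. The number of $j$-faces of the nerve is then at most
\begin{equation}\label{eq:count}
\sum_x\binom{\ell(x)+1}{j+1}=\sum_{i\geq j}\binom ij\,|Z_i^+|.
\end{equation}
We may therefore assume that $Z_j\neq\emptyset$.

Let $x\in Z_j^+$. Apply Lemma \ref{compare} $j$ times with $S=\{x\}$, for $r=0,4q,\ldots,4q(j-1)$. Since $2^{1/q}-1\leq 1/q$, we obtain
$$1=\big|Z_j^+\cap B(x,0)\big|\leq (2/q)^j\,|B(x,4qj)|.$$
Now let $S$ be a maximal subset of $Z_j^+$ whose elements are at pairwise distance more than $8qj$. The balls $B(x,4qj)$ for $x\in S$ are disjoint, so $|S|\leq M_j$. By maximality, $Z_j^+\subseteq B(S,8qj)$.

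Set $\lambda=2((1+M_j)^{1/q}-1)$. The hypothesis on $q$ forces $q\geq2$, so $M_j\leq n$, and
$$\lambda\leq\frac{3\log(1+M_j)}{q}<\frac12.$$
Applying Lemma \ref{compare} $j$ times to $S$, for $r=8qj,8qj+4q,\ldots,12qj-4q$, gives $|Z_j^+|\leq\lambda^jn$. For $i\geq j$ we have $Z_{i+1}^+\subseteq B(S,8qj)$, so the lemma also gives $|Z_{i+1}^+|\leq\lambda|Z_i^+|$. Hence \eqref{eq:count} is at most
$$n\sum_{i\geq j}\binom ij\lambda^i=\frac{n\lambda^j}{(1-\lambda)^{j+1}}\leq 2^{j+1}n\lambda^j\leq 2\cdot3^jM_j\log^j(1+M_j).$$
This proves (iii).
\hfill$\square$\medskip

\section{Lower bounds on the number of facets}

We now prove Theorem \ref{main2}. We keep the notation of Section 2 and write $N=f_d(\Delta)$. Proposition \ref{graph} will apply when $\log N$ is at most a small multiple of $d$. The remaining range is handled by the next lemma.

\begin{lemma}\label{random}
There are a connected simplicial complex $Y$ of dimension at most $k$ and a map $\beta:Y\to\Delta$ that satisfy (a) and (b) of Theorem \ref{main2}, such that $Y$ has at most $2^{k+1}(4k+6)N/(d+1)$ faces.
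\end{lemma}

\begin{proof}
Order the vertices of $\Delta$ linearly. For a facet $F$, let $\iota(F)$ be the set of its first $k+1$ vertices. For each vertex $v$, consider the subgraph of $\Gamma$ induced on $\{F:v\in\iota(F)\}$. Let $\U$ be the family of the connected components of all these subgraphs, each labeled by its vertex $v$.

If $R\in P$, then the first vertex $\min R$ of $R$ lies in $\iota(F)$ for every facet $F\supseteq R$. These facets are pairwise adjacent, so they lie in one member $U(R)$, which has label $\min R$. Thus $\U$ is admissible. Sending each member to its label defines a simplicial map $\beta:Y(\U)\to\Delta$. Since $\beta\alpha$ sends the barycenter of $R$ to $\min R\in R$, it is linearly homotopic to the inclusion. So Lemma \ref{nerve} applies.

Each facet $F$ lies in exactly $k+1$ members. They form a face $\Sigma(F)$ of $Y(\U)$, and these faces generate $Y(\U)$. Let $s(F)$ be the number of facets $F'$ with $|F\cap F'|=d$ and $\iota(F')=\iota(F)$. Each such $F'$ has $\Sigma(F')=\Sigma(F)$. Hence the number of distinct faces $\Sigma(F)$ is at most $\sum_F 1/(1+s(F))$.

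Now choose the ordering uniformly at random. If $|F\cap F'|=d$, then $\iota(F')=\iota(F)$ unless one of the two vertices outside $F\cap F'$ is among the first $k+1$ vertices of $F\cup F'$. This exception has probability at most $2(k+1)/(d+2)$. So the expected value of $d+1-s(F)$ is at most $2(k+1)$. By Markov's inequality, $s(F)\leq(d+1)/2$ with probability at most $4(k+1)/(d+1)$. The expected value of $1/(1+s(F))$ is therefore at most $(4k+6)/(d+1)$, and some ordering gives the stated bound.
\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{main2}: \ }
Let $q=\lfloor d/(300k^3)\rfloor$. Suppose first that $\log(1+N)>q/8$. Then for $j\leq k$,
$$\log\left(2+\frac N{d^{j+1}}\right)\geq\max\Big\{\log 2,\ \frac q8-(k+1)\log d\Big\}\geq\varepsilon_k d,$$
where $\varepsilon_k>0$ depends only on $k$. In this case the bound of Lemma \ref{random} implies (c).

Suppose now that $\log(1+N)\leq q/8$. Then $q\geq1$, and so $q\geq d/(600k^3)$. Choose a maximal set $\mathcal N$ of facets that are at pairwise distance at least three in $\Gamma$. The balls of radius one about these facets are disjoint, so
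$$n:=|\mathcal N|\leq N/(d+2).$$
Assign each facet to a nearest element of $\mathcal N$, and call the set of facets assigned to $x\in\mathcal N$ the cell of $x$. It contains $B(x,1)$ and is contained in $B(x,2)$, so it is connected in $\Gamma$.

Let $H$ be the graph on $\mathcal N$ in which distinct $x$ and $y$ are adjacent if their cells contain adjacent facets. This graph is connected, and its adjacent vertices are at distance at most five in $\Gamma$. Apply Proposition \ref{graph} to $H$, and replace each $W\in\W$ by the union of the cells of its elements. The resulting family $\U$ has the same nerve as $\W$, and its members are connected in $\Gamma$. The facets that contain a given $R\in P$ are pairwise adjacent, so they are assigned to the vertices of a single ball of radius one in $H$. Thus $\U$ is admissible.

The members of $\U$ have diameter at most $5(24qk+2)+4\leq134qk$ in $\Gamma$, and
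$$k+k(k+1)\cdot134qk\leq300k^3q\leq d.$$
By Lemmas \ref{nerve} and \ref{small}, the complex $Y=Y(\U)$ satisfies (a) and (b). Finally,
$$M_j=n\left(\frac2q\right)^j\leq(1200k^3)^j\,\frac{N}{d^{j+1}},$$
so (c) follows from Proposition \ref{graph}(iii).
\hfill$\square$\medskip

\smallskip\noindent{\it Proof of the lower bound in Theorem \ref{main1}: \ }
Let $\pi_1(\Delta)=G$. By the lower bound theorem, a PL $(d-1)$-sphere with $p$ vertices has at least $(d-1)p-(d+1)(d-2)$ facets. Summing over the vertex links of $\Delta$ gives
$$(d+1)N\geq2(d-1)f_1(\Delta)-(d+1)(d-2)f_0(\Delta).$$
Equivalently,
$$N\geq\frac{2(d-1)}{d+1}\,g_2(\Delta)+d\,f_0(\Delta)-(d-1)(d+2).$$
Together with \eqref{eq:MN} and $f_0(\Delta)\geq d+2$, this yields \eqref{eq:rank}. In particular, $N\geq d^2m$.

Next apply Theorem \ref{main2} with $k=2$. Contracting a spanning tree of $Y$ gives a presentation of $G$ with one relator of length at most three for each triangle. Writing $x=N/d^3$, we get
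$$\tau\leq f_2(Y)\leq C_2\,x\log^2(2+x).$$
Hence either $x\geq\tau$, or $x\geq\tau/(C_2\log^2(2+\tau))$. Averaging this bound on $N$ with the previous one completes the proof.
\hfill$\square$\medskip

\smallskip\noindent{\it Proof of the lower bound in Theorem \ref{main3}: \ }
Let $X'$ be an $h$-dimensional complex that dominates $X$, and suppose that $\Delta$ dominates $X$. The identity of $X$ is then homotopic to a composite $X\to X'\to\Delta\to X$. Apply Theorem \ref{main2} with $k=\max\{h,2\}$. By (b), the middle map factors through $Y$, so $Y$ dominates $X$. Therefore $\dim Y\geq h$, and $f_h(Y)\geq1$. By (c), this forces $N\geq c_hd^{h+1}$.
\hfill$\square$\medskip

Theorem \ref{main2} also bounds torsion. Take $k=j\geq2$. The map $\beta\alpha$ induces an isomorphism on $H_{j-1}(\,\cdot\,;\ZZ)$, so $H_{j-1}(\Delta;\ZZ)$ is a direct summand of $H_{j-1}(Y;\ZZ)$. By Hadamard's inequality, the torsion subgroup of the latter has order at most $(j+1)^{f_j(Y)/2}$. Thus the logarithm of the order of the torsion in $H_{j-1}(\Delta;\ZZ)$ satisfies a bound of the same form as (c).

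\section{Manifolds with few facets}

It remains to construct small triangulations. The dependence on $d$ comes entirely from the first lemma below.

\begin{lemma}\label{boundary}
Let $M$ be a combinatorial manifold, possibly with boundary, of dimension $r\geq2$ and with $t$ facets. Let $L$ be a connected induced $h$-dimensional subcomplex in the interior of $M$. For every $d\geq r-1$, there is a $(d+1)$-dimensional regular neighborhood $W$ of $L$ whose boundary has a combinatorial triangulation with at most $t\,d^{h+1}$ facets.
\end{lemma}

\begin{proof}
Let $Q$ be the join of $M$ with the boundary of a $(d-r+1)$-simplex; for $d=r-1$ this means $Q=M$. Then $Q$ has at most $td$ facets. The link in $Q$ of each vertex of $L$ is a PL $d$-sphere, so the union of the open stars of these vertices is a PL $(d+1)$-manifold.

Let $\phi:Q\to[0,1]$ be the simplicial map that equals $1$ on the vertices of $L$ and $0$ on all other vertices. As $L$ is induced, $W=\phi^{-1}[1/2,1]$ is a regular neighborhood of $L$, with boundary $\phi^{-1}(1/2)$; see \cite[Chapter 3]{RS}.

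Each facet of $Q$ that meets $L$ is a join $\sigma*\rho$, where $\sigma\in L$ and $\rho$ is disjoint from $L$. It meets $\partial W$ in a copy of $\sigma\times\rho$. Fix an ordering of the vertices of $Q$, and give all these products the corresponding staircase triangulations. These agree on common faces. Each product is cut into $\binom{d}{\dim\sigma}\leq d^h$ simplices, and the bound follows.
\end{proof}

In this situation $W$ deformation retracts to $L$, and $W\setminus L$ deformation retracts to $\partial W$. By general position, the pair $(W,\partial W)$ is $(d-h)$-connected. Consequently:
\begin{itemize}
\item if $d\geq2h\geq2$, then $\partial W$ is connected and dominates $L$;
\item if $h\leq2$ and $d\geq4$, then $\pi_1(\partial W)\cong\pi_1(L)$.
\end{itemize}

\smallskip\noindent{\it Proof of the upper bound in Theorem \ref{main3}: \ }
Since $X$ is compact, it is dominated by a finite connected CW complex of dimension $h$, and hence by a connected $h$-dimensional simplicial complex. Some subdivision of this complex is an induced subcomplex of a combinatorial $(2h+1)$-sphere. Now apply Lemma \ref{boundary}.
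\hfill$\square$\medskip

For Theorem \ref{main1} we must also control the dependence on the group. The next two lemmas are versions of known constructions; compare \cite{YCHLW} for the first and \cite{ALSY,FH} for the second. We include proofs of the forms that we need. All implied constants in the first lemma are absolute.

\begin{lemma}\label{bounded}
Suppose $G$ has a presentation with $t\geq1$ nonempty relators of length at most three, in which every generator occurs in some relator. Then $G$ is the fundamental group of a connected $2$-dimensional simplicial complex with $O(t\log(2+t))$ vertices, each of degree $O(1)$.
\end{lemma}

\begin{proof}
For each occurrence $o$ of a generator in a relator, take two points $o^-$ and $o^+$. Let $\Omega$ be the set of all these points, so that $n:=|\Omega|\leq6t$. The letter $o$ starts at $o^-$ and ends at $o^+$ if its exponent is $1$, and the other way round if its exponent is $-1$. Pair the end of each letter with the start of the cyclically next letter of the same relator. This is a perfect matching on $\Omega$.

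Let $s=\lceil\log_2n\rceil$, and choose two linear orders on $\Omega$. In the order $<_0$, if $o_1,\ldots,o_p$ are the occurrences of one generator, then $o_1^-,\ldots,o_p^-$ appear consecutively in this order, and so do $o_1^+,\ldots,o_p^+$. In the order $<_s$, matched points are consecutive. By radix sorting, there are orders $<_1,\ldots,<_{s-1}$ such that each $<_i$ arises from $<_{i-1}$ by moving a subset to the front, while keeping the order within this subset and within its complement.

Build a complex $A$ on the vertex set $\Omega\times\{0,\ldots,s\}$ as follows. Join the vertices of level $i$ by a horizontal path in the order $<_i$. Join $(\omega,i-1)$ to $(\omega,i)$ by a vertical edge. For each horizontal edge $\{(\omega,i),(\omega',i)\}$ with $i\geq1$, attach a $2$-cell along this edge, the two vertical edges below its ends, and the segment of level $i-1$ between $\omega$ and $\omega'$. Each edge of level $i-1$ lies in at most three such segments. Working down from the top, we can collapse $A$ to the path of level $0$. So $A$ is contractible.

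Next add an edge $e_o$ from $(o^-,0)$ to $(o^+,0)$ for each occurrence $o$. For consecutive occurrences $o,o'$ of one generator, attach a square along $e_o$, $e_{o'}$ and two edges of level $0$. For each relator, attach a $2$-cell that runs through the edges $e_o$ of its letters in turn. Between two letters, its boundary climbs vertically to level $s$, crosses one horizontal edge, and descends again. Contracting $A$ shows that the resulting complex has fundamental group $G$.

This complex has $O(ns)$ vertices, all of bounded degree, and each edge is traversed a bounded number of times by the attaching maps. Subdivide each edge into three. Triangulate each $2$-cell by a collar of triangles leading to a new inner polygon, followed by a zigzag triangulation of that polygon. This gives a simplicial complex with the required properties.
\end{proof}

\begin{lemma}\label{thicken}
Let $K$ be a $2$-dimensional simplicial complex with $n$ vertices, each of degree at most $\delta$. Then some subdivision of $K$ is an induced subcomplex in the interior of a combinatorial $5$-manifold with boundary that has $O_\delta(n)$ facets.
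\end{lemma}

\begin{proof}
Color the vertices of $K$ with $\delta^2+1$ colors so that vertices at distance one or two get different colors. This gives a simplicial map $\kappa$ from $K$ to the $2$-skeleton of the simplex on the set of colors, and $\kappa$ is injective on the closed star of each vertex. Fix a combinatorial $5$-sphere $S$, depending only on $\delta$, that contains a subdivision of this skeleton. Subdivide $K$ accordingly. Now $K$ has $O_\delta(n)$ faces, and $\kappa:K\to S$ is simplicial and injective on closed stars.

For each nonempty face $\sigma$ of $K$, let $H_\sigma$ be a copy of the closed star of the barycenter of $\kappa(\sigma)$ in $\sd(\sd(S))$. Two such stars in $S$ meet only if the corresponding faces of $S$ are comparable. Whenever $\sigma\subset\sigma'$, glue $H_\sigma$ to $H_{\sigma'}$ along the intersection of the two stars. Call the resulting space $M$.

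If $\sigma'$ and $\sigma''$ are both comparable with $\sigma$, then all three lie in the closed star of one vertex. So $\sigma'$ and $\sigma''$ are comparable exactly when their images are. It follows that the pieces $H_\sigma$ through any point of $M$ are indexed by a chain of faces. Let $v$ be a vertex of the smallest face in this chain. Near the point, $M$ coincides with the second derived neighborhood in $S$ of the image of the closed star of $v$. Hence $M$ is a compact PL $5$-manifold with $K$ in its interior. It is a union of $O_\delta(n)$ embedded simplices, and its barycentric subdivision is the desired triangulation.
\end{proof}

\smallskip\noindent{\it Proof of the upper bound in Theorem \ref{main1}: \ }
Take a presentation of $G$ with $\tau$ relators of length at most three. Let $p$ be the number of generators that occur in no relator. Then $G$ is the free product of a free group of rank $p$ and the group $G_0$ presented by the remaining generators and all the relators. Since $G$ maps onto the free factor, $p\leq m$.

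If $\tau\geq1$, then Lemmas \ref{bounded}, \ref{thicken} and \ref{boundary} give a connected closed combinatorial $d$-manifold with fundamental group $G_0$ and $O(d^3\tau\log(2+\tau))$ facets. K\"uhnel \cite{Kuhnel} constructed a closed combinatorial $d$-manifold with fundamental group $\ZZ$ as the boundary of a complex with $2d+3$ facets of dimension $d+1$. It has at most $(2d+3)(d+2)$ facets. Form the connected sum of $p$ copies of K\"uhnel's manifold and, when $\tau\geq1$, the manifold just constructed. It has fundamental group $G$, and its number of facets satisfies the stated bound.
\hfill$\square$\medskip

We end with two consequences of these constructions. First, Theorem \ref{main2}(c) is sharp in each degree $j$, apart from the logarithm. Indeed, for $d\geq2j$, Theorem \ref{main3} provides a $d$-manifold with $O_j(d^{j+1})$ facets that dominates the $j$-sphere. The connected sum of $b$ copies has $O_j(b\,d^{j+1})$ facets, and its $j$th Betti number mod $2$ is at least $b$. So any $Y$ that satisfies (b) has $f_j(Y)\geq b$.

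Second, for $d\geq4$ the least number of facets of a combinatorial homology $d$-sphere that is not simply connected has order exactly $d^3$. The lower bound holds because a nontrivial perfect group is not free. For the upper bound, apply Lemma \ref{boundary} to a fixed acyclic $2$-complex in the $5$-sphere with nontrivial fundamental group; the boundary of its neighborhood is a homology sphere by Lefschetz duality. Bounds in terms of ordinary Betti numbers say nothing about these manifolds, and \eqref{eq:rank} gives only a bound of order $d^2$.

It would be interesting to know whether the logarithm in Theorem \ref{main2}(c) is needed, and whether the relations of $\pi_1(\Delta)$ obey a sharp inequality in terms of $g_3(\Delta)$.

\end{document}
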